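# Fully Dynamic Maximal Independent Set in Constant Expected Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We maintain a maximal independent set of a graph under edge insertions and deletions in $O(1)$ expected time per update, without amortization, against an oblivious adversary. The best previous bound was $O(\log^3 n)$. The set we maintain is exactly the random greedy one. The same method maintains the random greedy maximal matching in $O(1)$ expected time per update.

## 1. Introduction

An $n$-vertex graph, initially empty, undergoes a sequence of edge insertions and deletions. The sequence is fixed in advance (an *oblivious adversary*). After each update we must hold a maximal independent set (MIS). We write $m$ for the number of edges and $\Delta$ for the maximum degree.

Constant amortized update time is known for two closely related problems: maximal matching [Sol16] and $(\Delta+1)$-coloring [HP20, BGK+22]. For MIS it was not known, even with amortization.

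| Source | Update time for MIS |
|---|---|
| Assadi, Onak, Schieber, Solomon [AOSS18] | $O(m^{3/4})$ amortized, deterministic |
| Chechik, Zhang [CZ19] | $O(\log^4 n)$ expected |
| Behnezhad, Derakhshan, Hajiaghayi, Stein, Sudan [BDH+19] | $O(\log^2 n\log^2\Delta)$ expected |
| Blelloch, Brady, Dhulipala, Fineman, Lo [BBD+26] | $O(\log^3 n)$ expected |
| **This paper** | **$O(1)$ expected** |

The *random greedy MIS* scans the vertices in a uniformly random order and takes each vertex that has no neighbor already taken. The *random greedy matching* does the same with edges. Censor-Hillel, Haramaty and Karnin [CHK16] showed that an update changes at most one vertex of the random greedy MIS in expectation. The difficulty is to find the changes quickly.

**Theorem 1.** On a word RAM, after $O(n)$ preprocessing and with $O(n+m)$ expected space, each of the following can be maintained explicitly so that every update takes $O(1)$ expected time:

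1. the random greedy MIS, together with the earliest MIS neighbor of every other vertex;
2. the random greedy maximal matching.

Part 1 also maintains the exact output of the Pivot algorithm for correlation clustering [ACN08].

Part 2 improves the $O(\log^2 n\log^2\Delta)$ bound of [BDH+19] for the random greedy matching. For arbitrary maximal matchings, non-amortized guarantees are studied in [BFH19, DK26]. We know of no earlier constant bound without amortization.

Bernstein, Forster and Henzinger [BFH19, Theorem 1.1] convert expected time $\alpha$ for each update into time $O(\alpha\log^2 n)$ for each update with high probability. Their reduction keeps $O(\log n)$ copies of the structure and a pointer to a valid one. Both problems therefore have $O(\log^2 n)$ worst-case update time with high probability in that sense.

Obliviousness is a natural restriction. Against adaptive adversaries, combinatorial MIS algorithms face polynomial conditional lower bounds [BBF+26].

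### Ideas and credit

The algorithm adapts the *lazy leaders* that Bateni, Esfandiari, Jayaram and Mirrokni [BEJM21] introduced for dynamic $k$-center clustering. Each vertex follows a leader that need not be its true eliminator. A follower searches for a new leader only when its current one fails, and a priority queue handles these repairs in rank order.

We use this scheme within each edge update. A vertex that loses its leader follows its lowest-ranked surviving candidate, without knowing whether that candidate will join the MIS. Because leaders are checked lazily, no neighborhood is ever sorted or placed in the queue. Neighborhoods are retrieved from geometric levels of residual graphs, as in [CZ19].

The other ingredient is a new structural bound, Theorem 2: the total residual degree of all affected vertices has constant expectation. Earlier analyses use a high-probability bound on the maximum residual degree, which loses logarithms. We instead count paths of every length that leave the set where the old and new greedy runs disagree.

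The length-one case of this count is akin to the "dangerous path" argument of Dalirrooyfard, Makarychev and Mitrović [DMM26], which reproves a theorem of Yoshida, Yamamoto and Ito [YYI09]. The first-moment cancellation used in Lemma 3(d) and Section 3.4 also appears in [BBD+26]. Lemma 7 is a backwards analysis in the style of Seidel.

## 2. Ranks, levels and the structural theorem

Give each vertex an independent exponential *rank* $\pi(v)$ of mean 1, and say that the clock of $v$ *rings* at time $\pi(v)$. Section 6 handles finite precision.

All vertices start *alive*. When an alive vertex $w$ rings, it joins the MIS and kills itself and its alive neighbors. The vertex that kills $v$ is its *eliminator* $e(v)$. The *death time* of $v$ is $k(v)=\pi(e(v))\le\pi(v)$.

**Levels.** Put $U(t)=1-e^{-t}$. Partition $(0,\infty]$ into intervals called *levels*, as follows. The last level is $\{t:U(t)\ge 15/16\}=[\ln 16,\infty]$. Below it, two times share a level if their $U$-values agree after truncation to 7 significant bits. Let $\sigma(t)$ be the left endpoint of the level of $t$, and write $\log^+x=\max(0,\ln x)$. Then:

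* **(L1)** Every level but the last has the form $[\sigma,\sigma')$ with $\sigma'\le 5\sigma/4$. Indeed, $\sigma'-\sigma\le 16\,(U(\sigma')-U(\sigma))\le U(\sigma)/4\le\sigma/4$.
* **(L2)** Only $O(1+\log^+(1/t))$ levels meet $[t,\infty]$.

Fix graphs $G^-$ and $G^+=G^-+ab$, and run greedy on both with the same ranks. Let $k^-,k^+$ be the death times. The neighborhoods $N(v)$ and $N[v]=N(v)\cup\{v\}$ refer to $G^+$.

Call $v$ *affected* if $k^-(v)\ne k^+(v)$. For such $v$ define
$$t_v=\min(k^-(v),k^+(v)),\qquad \operatorname{vol}(v)=\bigl|\{x\in N(v):\max(k^-(x),k^+(x))\ge\sigma(t_v)\}\bigr|.$$

**Theorem 2.** Let $A$ be the number of affected vertices, and let $F$ be the number of vertices that lie in exactly one of the two independent sets. With absolute constants:

1. $\mathbb E\sum_{v\text{ affected}}\bigl(1+\operatorname{vol}(v)+\log^+(1/t_v)\bigr)=O(1)$.
2. $\mathbb E[F^2]\le 3$ and $\mathbb E[A^{4/3}]=O(1)$.

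## 3. Proof of Theorem 2

### 3.1 The coupled process

Let $C_t$ be the set of vertices alive in both runs just after time $t$, and $D_t$ the set alive in exactly one. The affected vertices are those that ever enter $D$, and $v$ enters at time $t_v$. We often drop the subscript $t$. Write $d_C(v)=|N(v)\cap C|$ and $d_D(v)=|N(v)\cap D|$.

Given the history, each vertex of $C\cup D$ rings at rate 1, and other rings change nothing. A ring of $v\in C\cup D$ has one of three effects.

* **Trigger:** $v\in\{a,b\}$ and both $a,b\in C$. The other endpoint moves to $D$, and the rest of $N[v]$ leaves $C$.
* **Common ring:** any other $v\in C$. All of $N[v]$ leaves $C\cup D$.
* **Flip:** $v\in D$. Then $v$ leaves $D$, its neighbors in $C$ move to $D$, and some of its neighbors in $D$ may die.

The set $D$ is empty before the trigger, and $a,b\notin C$ after it.

The two alive sets form a finite Markov chain. We repeatedly use a standard fact: if events occur at a state-dependent rate $R_t$ and $f\ge 0$, then the expected sum of $f$ over the event times is $\int f(t)\,\mathbb E R_t\,dt$. Integrals are over $(0,\infty)$ unless stated otherwise.

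A *live path* of length $j\ge1$ is an induced path $P=(x_0,\dots,x_j)$ of $G^+$ with $x_1,\dots,x_j\in C$, such that either

* $x_0\in D$, or
* $x_0\in C$ and $\{x_0,x_1\}=\{a,b\}$. In this case $P$ is called *initial*.

Let $\mathcal P_j$ be the set of live paths of length $j$. For $P\in\mathcal P_j$ we use the following notation.

* The *clocks of $P$* are those of $x_0,\dots,x_{j-1}$, in this order.
* $P^-$ is $P$ without its last vertex.
* $q(P)$ is the number of $z$ such that $(x_0,\dots,x_j,z)$ is live.
* $r(P)$ is the number of unrung clocks whose ring would make $P$ cease to be live.

Finally, put
$$\alpha(t)=\mathbb E|D_t\setminus\{a,b\}|,\qquad \beta(t)=\mathbb E\sum_{x\in D_t\cap\{a,b\}}d_C(x).$$

**Lemma 3.**

(a) Live paths of length $j$ are created at total rate $|\mathcal P_{j+1}|$.

(b) Every $P\in\mathcal P_j$ has $r(P)\ge d_C(x_j)+d_D(x_j)\ge q(P)$. If $j\ge2$, then $r(P)\ge q(P)+q(P^-)$. If $j=1$ and $x_0\in D$, then $r(P)\ge q(P)+d_C(x_0)+d_D(x_1)$.

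(c) $\int\mathbb E\sum_{P\in\mathcal P_1\text{ initial}}q(P)\,dt\le1$.

(d) $\alpha'\le\beta$ and $\int\beta(t)\,dt/t\le2$.

(e) If $v$ is affected and $s<t_v$, then some path that is live at time $s$ ends at $v$ and has its clocks ring, in order, during $(s,t_v]$.

*Proof.* (a) The set $C$ only shrinks. So a path $(x_0,\dots,x_j)$ becomes live only when $x_0$ moves into $D$, through a trigger or flip at a neighbor $v$. That ring removes all of $N[v]$ from $C$, while $x_1,\dots,x_j$ stay in $C$. Hence $(v,x_0,\dots,x_j)$ is induced and was live just before. Conversely, when the first vertex of a path in $\mathcal P_{j+1}$ rings, the rest of that path becomes newly live.

(b) The path $P$ is destroyed by the ring of any vertex of $C$ adjacent to a vertex of $P$. It is also destroyed by the ring of any vertex of $D$ adjacent to $x_j$. This gives the first claim. The vertices counted by $q(P)$ lie in $C$ and are not adjacent to $x_{j-1}$. Those counted by $q(P^-)$, or by $d_C(x_0)$ when $j=1$, lie in $C$ and are adjacent to $x_{j-1}$. So the other two claims count disjoint sets of clocks.

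(c) The sum is at most the number of vertices of $C\setminus\{a,b\}$ adjacent to $a$ or $b$. While $a,b\in C$, the ring of any such vertex ends the period in which $a,b\in C$. That happens at most once.

(d) Flips add vertices to $D\setminus\{a,b\}$ at rate $\sum_{x\in D}d_C(x)$. Common rings remove vertices from it at rate $\sum_{x\in D\setminus\{a,b\}}d_C(x)$. Hence $\alpha'\le\beta$.

Let $\mathcal E$ be the event that the endpoint placed in $D$ by the trigger is later killed by a common ring, and let $\tau$ be the time of that ring. This event occurs at expected rate $\beta$, so $\int\beta\,dt/t=\mathbb E[\mathbf 1_{\mathcal E}/\tau]$.

Let $I$ be the greedy MIS of $G^--\{a,b\}$. Let $T$ be the least rank of a vertex of $I$ adjacent to $a$ or $b$, or $\infty$ if there is none. Then $T$ is independent of $\pi(a)$ and $\pi(b)$. We claim that on $\mathcal E$,
$$\min(\pi(a),\pi(b))<T\le\tau.$$

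Say $\pi(a)<\pi(b)$, so that $\pi(a)<\tau<\pi(b)$. Before time $\pi(a)$, both runs select exactly the vertices of $I$. Since $a$ and $b$ survive until then, $T>\pi(a)$.

Suppose $T>\tau$. Then $\{a\}\cup\{v\in I:\pi(v)\le\tau\}$ is independent, and every other vertex of rank at most $\tau$ has a lower-ranked neighbor in it. It is therefore the set selected by time $\tau$ in $G^-$. So the vertex that kills $b$ at time $\tau$ lies in $I$, which contradicts $T>\tau$. This proves the claim.

Since $\Pr[\min(\pi(a),\pi(b))<T\mid T]\le2T$, we get $\mathbb E[\mathbf 1_{\mathcal E}/\tau]\le2$.

(e) The *parent* of an affected vertex is the neighbor whose ring moved it into $D$. Follow parents from $v$ until reaching a vertex of $D_s$ or the trigger vertex. Reversing this sequence gives $x_0,\dots,x_j=v$ with $x_1,\dots,x_j\in C_s$ and
$$s<\pi(x_0)<\dots<\pi(x_{j-1})=t_v.$$
If $x_0$ is the trigger vertex, then $x_0\in C_s$ and $\{x_0,x_1\}=\{a,b\}$. For $l\ge i+2$, the vertex $x_l$ is still in $C$ after $x_i$ rings, so $x_l\notin N[x_i]$. Thus the path is induced, and it is live at time $s$. ∎

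### 3.2 Counting live paths

Let $p_j(t)=\mathbb E|\mathcal P_j|$ and $w_j(t)=\mathbb E\sum_{P\in\mathcal P_j}r(P)$, both at time $t$. Note that $p_{j+1}=\mathbb E\sum_{P\in\mathcal P_j}q(P)$. By Lemma 3(a),
$$p_j'=p_{j+1}-w_j. \tag{1}$$
For a fixed graph, $p_j$ and $w_j$ are bounded. They decay exponentially, because no path is live once all clocks have rung. This justifies the integrations below.

Take $j=1$ in (1). Since $p_1(0)=2$, we have $\int(w_1-p_2)\,dt=2$. Lemma 3(b) then gives
$$\int\mathbb E\Bigl[\sum_{x\in D}d_C(x)^2+\sum_{y\in C}d_D(y)^2\Bigr]dt\le2. \tag{2}$$

**Lemma 4.** $J:=\int\mathbb E\sum_{x\in D}d_C(x)\,dt/t\le4$.

*Proof.* By Lemma 3(d), $\alpha(t)\le\int_0^t\beta$. Exchanging the order of integration gives $\int\alpha\,dt/t^2\le\int\beta\,dt/t\le2$. By Cauchy–Schwarz and (2), the vertices outside $\{a,b\}$ contribute at most
$$\Bigl(\int\alpha\,\frac{dt}{t^2}\Bigr)^{1/2}\Bigl(\int\mathbb E\sum_{x\in D}d_C(x)^2\,dt\Bigr)^{1/2}\le2$$
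to $J$. The vertices $a,b$ contribute $\int\beta\,dt/t\le2$. ∎

**Lemma 5.** For every $j\ge1$, $\int t^{j-1}w_j(t)\,dt\le12\,j!$.

*Proof.* For $j\ge2$ let $K_j=\int t^{j-2}p_j\,dt$, which is finite. Multiply (1) by $t^{j-1}$ and integrate by parts:
$$\int t^{j-1}w_j\,dt=K_{j+1}+(j-1)K_j\qquad(j\ge2). \tag{3}$$
By Lemma 3(b),
$$w_j-p_{j+1}\ge\mathbb E\sum_{P\in\mathcal P_j}q(P^-)=\mathbb E\sum_{P\in\mathcal P_{j-1}}q(P)^2 .$$
Hence
$$\int t^{j-1}\,\mathbb E\sum_{P\in\mathcal P_{j-1}}q(P)^2\,dt\le(j-1)K_j\qquad(j\ge2). \tag{4}$$

First consider $K_2=\int\mathbb E\sum_{P\in\mathcal P_1}q(P)\,dt$. Initial paths contribute at most 1, by Lemma 3(c). There are $\sum_{x\in D}d_C(x)$ other paths in $\mathcal P_1$. Write $q=t^{-1/2}\cdot t^{1/2}q$. By Cauchy–Schwarz and (4), these other paths contribute at most $\sqrt{JK_2}$. Thus $K_2\le1+2\sqrt{K_2}$, and so $K_2\le6$.

For $j\ge3$, Cauchy–Schwarz and (4) give
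$$K_j=\int\mathbb E\sum_{P\in\mathcal P_{j-1}}t^{(j-3)/2}\cdot t^{(j-1)/2}q(P)\,dt\le\sqrt{K_{j-1}\cdot(j-1)K_j}.$$
So $K_j\le(j-1)K_{j-1}$, and by induction $K_j\le6\,(j-1)!$. Now (3) proves the lemma for $j\ge2$. Finally, $\int w_1\,dt=2+K_2\le8$. ∎

### 3.3 Proof of Theorem 2(1)

Let $\varphi(s)=3s/2$ for $s<2$, and $\varphi(s)=\infty$ for $s\ge2$. In both cases, a clock that has not rung by time $s$ rings in $(s,\varphi(s)]$ with probability at most $s/2$. So $j$ given unrung clocks ring there in a given order with probability at most $(s/2)^j/j!$. Define
$$Y(s)=\sum_{\substack{v\text{ affected}\\ s<t_v\le\varphi(s)}}|N(v)\cap(C_s\cup D_s)|.$$

Each $v$ in this sum is the last vertex of a path $P$ as in Lemma 3(e). By Lemma 3(b), its term is at most $r(P)$, evaluated at time $s$. Conditioning on the history up to time $s$ gives
$$\mathbb EY(s)\le\sum_{j\ge1}\frac{(s/2)^j}{j!}\,w_j(s).$$
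By Lemma 5,
$$\int\mathbb EY(s)\,\frac{ds}{s}\le\sum_{j\ge1}12\cdot2^{-j}=12.$$

Now fix an affected $v$, let $\sigma=\sigma(t_v)$, and take any $s\in[5\sigma/6,\sigma)$. Then $s<t_v\le\varphi(s)$. For the last level this holds because $\frac56\ln16>2$, and for the other levels it follows from (L1). Every vertex counted by $\operatorname{vol}(v)$ lies in $C_s\cup D_s$. So $v$ contributes at least $\ln(6/5)\operatorname{vol}(v)$ to $\int Y(s)\,ds/s$. Therefore
$$\mathbb E\sum_v\operatorname{vol}(v)\le\frac{12}{\ln(6/5)}<66.$$
Also $\operatorname{vol}(v)\ge1$, because it counts the parent of $v$.

It remains to bound the logarithmic terms. Apart from the trigger, vertices enter $D$ at rate $\sum_{x\in D}d_C(x)$. Since $\log^+(1/t)\le1/t$, they contribute at most $J\le4$ in expectation. The trigger contributes at most $\mathbb E\log^+\bigl(1/\min(\pi(a),\pi(b))\bigr)=O(1)$. ∎

### 3.4 Proof of Theorem 2(2)

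The total number of flips is $F$. Let $M_t$ be $|D_t|$ plus the number of flips so far. Then $M_0=0$ and $M_\infty=F$.

The trigger changes $M$ from 0 to 1. A flip at $x$ raises $M$ by at most $d_C(x)$. A common ring at $y$ lowers it by exactly $d_D(y)$. Apart from the trigger, the drift of $M^2$ is therefore at most
$$\sum_{x\in D}\bigl(2Md_C(x)+d_C(x)^2\bigr)+\sum_{y\in C}\bigl(-2Md_D(y)+d_D(y)^2\bigr).$$
The terms containing $M$ cancel, since both sums count the edges between $C$ and $D$. By (2), $\mathbb EF^2\le1+2=3$.

Let $Z$ be the sum of $d_C(x)^2$ over all flips $x$, evaluated just before each flip. By (2), $\mathbb EZ\le2$. By Cauchy–Schwarz,
$$A\le1+\sum_{\text{flips }x}d_C(x)\le1+\sqrt{FZ}.$$
Since $(FZ)^{2/3}\le F^2/3+2Z/3$, we get $\mathbb EA^{4/3}=O(1)$. ∎

## 4. The MIS algorithm

### 4.1 Description

The ranks are drawn once. Each vertex $v$ stores a *leader* $\ell(v)$ and a doubly linked list of its *followers* $\{u:\ell(u)=v\}$. Write $\kappa(v)=\pi(\ell(v))$. Between updates $\ell(v)=e(v)$, so the MIS is $\{v:\ell(v)=v\}$.

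Each edge $uv$ is *filed* at both endpoints under the level of $\min(k(u),k(v))$. The nonempty (vertex, level) buckets are doubly linked lists, found through a hash table.

During an update, let $k,e$ denote the old death times and eliminators, and $k',e'$ the new ones. The filing uses the old values $k$ until the last step. For $t\le k(v)$, reading the buckets of $v$ from the level of $t$ upward yields
$$\operatorname{Near}(v,t)=\{x\text{ adjacent to }v\text{ in the new graph}:k(x)\ge\sigma(t)\}.$$
By (L2), for an affected $v$ we can compute $\operatorname{Near}(v,t_v)$ in time
$$O\bigl(1+\operatorname{vol}(v)+\log^+(1/t_v)\bigr). \tag{5}$$

The queue $Q$ is a binary heap of vertices, keyed by rank, with no duplicates. The lists $L(u)$ are unsorted and exist only during an update.

```
Update(ab), where π(a) < π(b):
 1. File the inserted edge, or remove the deleted edge.
 2. If inserting, ℓ(a) = a and κ(b) > π(a):  Capture(b, a).
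    If deleting and ℓ(b) = a:                Reassign({b}, π(a)).
 3. While Q is not empty:
      extract the vertex w of least rank;  t ← π(w)
      if ℓ(w) ≠ w:  Reassign(followers of w, t)
      else if L(w) exists:
          for each x in L(w) with κ(x) > t:  Capture(x, w)
 4. For every v whose leader was changed, first at time t_v,
    collect the edges from v to Near(v, t_v). Refile all collected
    edges using the new death times. Discard the lists L.

Capture(x, w):
    ℓ(x) ← w;  add x to Q

Reassign(X, t):
    for each u in X:  ℓ(u) ← u
    for each u in X:
        if L(u) does not exist:  L(u) ← {u} ∪ Near(u, t)
        delete from L(u) every x with κ(x) ≤ t
        ℓ(u) ← the vertex of least rank in L(u)
        add ℓ(u) to Q
```

### 4.2 Correctness

View the update as a sweep over all vertices in rank order. It performs Step 2 at $a$, performs an iteration of Step 3 at each vertex in $Q$, and otherwise does nothing. Put $L^0(v)=\{v\}\cup\operatorname{Near}(v,k(v))$.

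**Lemma 6.** After the sweep has handled all ranks up to $t$, every vertex $v$ is of one of three kinds.

* *Settled:* $k'(v)\le t$ and $\ell(v)=e'(v)$.
* *Untouched:* $k(v),k'(v)>t$, and $\ell(v)=e(v)$ has not been changed.
* *Orphan:* $k(v)\le t<k'(v)$, and $\{x\in L^0(v):k'(x)>t\}\subseteq L(v)\subseteq L^0(v)$. The leader $\ell(v)$ is the least-ranked vertex of $L(v)$, and it lies in $Q$.

Moreover, all ranks in $Q$ exceed $t$, and $Q$ contains every settled vertex of the old MIS whose rank exceeds $t$.

*Proof.* Initially every vertex is untouched. Suppose the sweep reaches $w$, and let $t=\pi(w)$. By induction, settled vertices have $\kappa<t$, and all others have $\kappa\ge t$. Also $\kappa(v)\le\pi(v)$ for every $v$.

A call Reassign$(X,t)$ works correctly if $X$ consists exactly of the vertices that have $\kappa=t$ and survive time $t$ in the new run. Indeed, after its first loop, $\kappa(x)\le t$ holds if and only if $k'(x)\le t$. So it leaves
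$$L(u)=\{x\in L^0(u):k'(x)>t\}. \tag{6}$$
This set contains $u$, and all its ranks exceed $t$. Thus each $u\in X$ is a valid orphan afterwards.

*Case $w=a$.* The two runs agree before time $t$. They differ at time $t$ only if $a$ and $b$ are both alive just before $t$, and then they differ only on $b$. Step 2 tests exactly this condition. On an insertion it settles $b$ and queues it. On a deletion it makes $b$ an orphan.

In the remaining cases $w\ne a$, and the edge $ab$ plays no role at time $t$. Indeed, if $w=b$, then $a$ is already dead in both runs.

*Case $w$ is not in the new MIS.* Then $w$ is settled, $\ell(w)\ne w$, and no vertex dies at time $t$ in the new run. The followers of $w$ are the orphans that chose $w$ and the untouched vertices with $k=t$. If there is a follower of the first type, then $w\in Q$. If there is one of the second type, then $w$ is a settled vertex of the old MIS, so again $w\in Q$. Hence all followers are reassigned, as required.

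*Case $w$ is in the new MIS.* Then $t\le\kappa(w)\le\pi(w)$, so $\ell(w)=w$. Every other follower of $w$ is an unsettled neighbor of $w$, and it correctly becomes settled. We must show that every unsettled neighbor $x$ of $w$ ends with $\ell(x)=w$.

If $w$ and $x$ are both untouched, then $w$ also kills $x$ in the old run. So $\ell(x)=w$ already.

Otherwise, the one with the smaller old death time (either one, in a tie) is an orphan, and its list contains the other.

* If $w\in L(x)$, then $t\le\kappa(x)\le\pi(w)$, so $\ell(x)=w$ already.
* If $x\in L(w)$, then $w=\ell(w)\in Q$. So $x$ is captured unless it already follows $w$.

Only unsettled neighbors of $w$ are captured, and their ranks exceed $t$. Finally, an old MIS vertex $x\ne w$ that dies now was untouched with $\ell(x)=x$. It must therefore have been captured, so it is in $Q$. ∎

When the sweep ends, $\ell=e'$. The lemma also shows that the vertices whose leader was changed are exactly the affected ones, and that the first change at $v$ happens at time $t_v$.

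Step 4 restores the filing. Suppose an edge $vx$ has $\min(k(v),k(x))\ne\min(k'(v),k'(x))$. Let $t$ be the least of these four numbers, attained at $v$, say. Then $v$ is affected, $t_v=t$ and $k(x)\ge t$. So $x\in\operatorname{Near}(v,t_v)$, and the edge is refiled.

### 4.3 Running time

The old and new graphs do not depend on the ranks, so Theorem 2 applies to each update. By (5) and Theorem 2(1), creating the lists and performing Step 4 take $O(1)$ expected time. It remains to pay for repeated list scans and for the heap.

For a vertex $u$ that becomes an orphan, let $c_u$ be the number of times it is reassigned. Let $S_u$ be the sum of the sizes of $L(u)$ just after these reassignments, and put $S=\sum_uS_u$. All scans of $L(u)$, including the one in Step 3, cost $O(|L^0(u)|+S_u)$ in total.

**Lemma 7.** $\mathbb ES\le2\,\mathbb E\sum_u|L^0(u)|=O(1)$, where the sum is over the vertices that become orphans.

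*Proof.* Fix $u$, and write
$$L_s=\{x\in L^0(u):k'(x)>s\},\qquad L_{s-}=\{x\in L^0(u):k'(x)\ge s\}.$$
The first reassignment contributes at most $|L^0(u)|$.

Consider a later one. By (6), the previous reassignment, at some time $t$, chose the least-ranked vertex $w$ of $L_t$. The present one occurs at time $\pi(w)$, because $w$ died at some time $s\in(t,\pi(w))$. At that time $s$:

* no vertex of $L_{s-}$ has rung, and
* the least-ranked vertex of $L_{s-}$, namely $w$, lies in $L_{s-}\setminus L_s$.

Charge $|L_{s-}|$, which bounds the new size of $L(u)$, to the ring at time $s$. Different reassignments of $u$ charge different rings.

Now condition on the history up to and including the $i$-th ring, and let $s$ be its time. This history determines whether $u$ became an orphan before $s$. If it did, the history also determines $L^0(u)$, because $\sigma(k(u))\le k(u)<s$. It therefore determines $L_{s-}$ and $L_s$.

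A charge is possible only if $L_{s-}$ is nonempty and none of its vertices has rung. In that case its least-ranked vertex is uniformly distributed in it. So the expected charge is at most
$$|L_{s-}|\cdot\frac{|L_{s-}\setminus L_s|}{|L_{s-}|}=|L_{s-}\setminus L_s|.$$
Summed over $i$, these quantities total at most $|L^0(u)|$.

Finally, $|L^0(u)|\le1+\operatorname{vol}(u)$, so Theorem 2(1) gives the bound $O(1)$. ∎

Each reassignment of $u$ after the first removes the failed leader from $L(u)$. The sizes summed in $S_u$ are thus distinct positive integers, and $c_u^2\le2S_u$.

Each affected vertex is captured at most once. So the number $H$ of heap insertions satisfies
$$H\le A+\sum_uc_u\le A+\sqrt{2AS}.$$
The heap costs $O(H\log(2+H))=O(H^{8/7})$. By Young's inequality, $(AS)^{4/7}\le\frac37A^{4/3}+\frac47S$. The heap therefore costs $O(A^{4/3}+S)$, which has expectation $O(1)$ by Theorem 2(2) and Lemma 7.

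This proves Theorem 1(1), up to the machine details in Section 6.

## 5. Maximal matching

Now the clocks are on the edges, and each edge draws its rank when it is inserted. A vertex is alive while it is unmatched. An edge that rings with both endpoints alive joins the matching. Thus $k(v)$ is the rank of the matching edge at $v$, or $\infty$ if there is none.

Define $C$, $D$, affected vertices, $t_v$ and $\operatorname{vol}$ as before. The ring of an edge $xy$ has the following effects.

* If $xy=ab$ and $a,b\in C$, both endpoints move to $D$ (the *trigger*).
* If $xy\ne ab$ and $x,y\in C$, both die.
* If $x\in D$ and $y\in C$, then $x$ dies and $y$ moves to $D$ (a *step* of $x$).
* If $x,y\in D$ are alive in the same run, both die.

Nothing else changes the state. In particular $|D|\le2$.

### 5.1 The structural bound

Define live paths as before, with "simple" in place of "induced". The clocks of a path are now its edges, in order. Lemma 3 holds with the term $d_D(x_1)$ omitted from the last claim of (b). We check each part.

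(a) A path becomes live exactly when its first vertex $x_0$ enters $D$ through an edge $vx_0$ and its other vertices remain in $C$. Since $v\notin C$ afterwards, $(v,x_0,\dots,x_j)$ is simple and was live. Conversely, when the first edge of a path in $\mathcal P_{j+1}$ rings, the rest of that path becomes newly live.

(b) The path $P$ is destroyed by any edge from a vertex of $P$ to $C$, and by any edge from $x_j$ to $D$. The quantity $q(P)$ counts edges from $x_j$ to $C\setminus P$. The quantity $q(P^-)$, or $d_C(x_0)$ when $j=1$, counts edges from $x_{j-1}$ to $C$. These two sets of edges are disjoint.

(c) The sum counts the edges from $\{a,b\}$ to $C\setminus\{a,b\}$. The ring of any of them ends the period in which $a,b\in C$.

(d) Only a step of $a$ or $b$ increases $|D\setminus\{a,b\}|$, so $\alpha'\le\beta$. Let $T=\min(k^-(a),k^-(b))$, which is independent of $\pi(ab)$. The trigger occurs exactly when $\pi(ab)<T$. After it, $a$ and $b$ each step at most once, at times at least $T$. Hence
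$$\int\beta\,\frac{dt}{t}\le2\,\mathbb E\bigl[\mathbf 1_{\pi(ab)<T}/T\bigr]\le2.$$

(e) Trace back from $v$ along the edges that moved vertices into $D$. Stop on reaching $D_s$ or on crossing $ab$. The resulting path is simple and live at time $s$, and its edges ring in order during $(s,t_v]$.

The omitted term only supplied the second sum in (2), which Lemmas 4 and 5 and Section 3.3 do not use. The trigger now contributes at most $2\,\mathbb E\log^+(1/\pi(ab))=O(1)$ to the logarithmic terms. So Theorem 2(1) holds for matchings, and so does
$$\int\mathbb E\sum_{x\in D}d_C(x)^2\,dt\le2. \tag{7}$$

### 5.2 The algorithm

Store the matching, and file the edges as in Section 4. On an update, first file or remove $ab$.

An insertion causes a trigger if and only if $\pi(ab)<\min(k(a),k(b))$. A deletion causes one if and only if $ab$ was in the matching. If there is no trigger, stop.

Otherwise simulate $D$ from time $t=\pi(ab)$, starting with $D=\{a,b\}$. Membership in $C_t$ can be tested in constant time: $y\in C_t$ if and only if $k(y)>t$ and $y$ has not yet entered $D$. When $x$ enters $D$, create $L(x)=\operatorname{Near}(x,t_x)$.

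In each round, every $x\in D$ proposes edges.

* If $x$ is alive in the old run, it proposes its old matching edge, if it has one.
* If $x$ is alive in the new run, it scans $L(x)$ and deletes the vertices outside $C\cup D$. It proposes $xy$ for each remaining $y\in C$ with $\pi(xy)<k(y)$. It also proposes $xy$ for each remaining $y\in D$ that is alive in the new run.

Advance $t$ to the least proposed rank, apply the transition for that edge, and record the change to the matching. When nothing is proposed, apply the recorded changes and refile edges as in Step 4.

**Correctness.** We first show that the edge causing the next change of $D$ is proposed. This is immediate unless it joins two vertices of $D$ that are alive in the new run. In that case the one that entered $D$ first (either one, in a tie) has the other in its list.

Conversely, while $D$ is unchanged, each $y\in C$ stays in $C$ until time $k(y)$. So any proposed edge would change $D$ if it rang before any other change. Hence the least proposal is exactly the next change.

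**Time.** A scan of $L(x)$ costs $O(1+d_C(x))$ plus the number of deletions. The number of rounds is at most the number of affected vertices. So Theorem 2(1) pays for list creation, first scans, deletions, the constant cost per round, and refiling.

Any further scan of $L(x)$ follows a step of the other vertex $x'\in D$. Such steps occur at rate $d_C(x')$. The remaining expected cost is therefore at most a constant times
$$\int\mathbb E\sum_{\substack{x,x'\in D\\x\ne x'}}d_C(x)\,d_C(x')\,dt\le\int\mathbb E\sum_{x\in D}d_C(x)^2\,dt\le2,$$
by $|D|\le2$ and (7). This proves Theorem 1(2).

## 6. Machine details

We assume words of $\Theta(\log n)$ bits and access to random words. The algorithms use ranks only to compare them and to find their levels. Both operations can be done on the uniform variable $U(\pi)$. Finding a level takes one most-significant-bit computation, which costs $O(1)$ with a table of size $O(n)$.

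We draw the bits of $U(\pi)$ on demand, in blocks of $c\lceil\log_2n\rceil$ bits. Let $B$ be the number of blocks needed to separate all current ranks and to determine their levels. Then $\Pr[B>i]=O(n^{4-ci})$.

An update always takes time polynomial in $n$ and $B$, with exponents independent of $c$. For a large enough constant $c$, the event $B>1$ therefore adds $O(1)$ to the expected time. When $B=1$, every rank operation takes constant time.

Edges and nonempty buckets are stored in hash tables with chaining, universal hashing and incremental resizing. The hash functions are independent of the ranks and of the updates. So each dictionary operation takes $O(1)$ expected time, without amortization. The expected space is $O(n+m)$. This completes the proof of Theorem 1. ∎

## References

* [ACN08] N. Ailon, M. Charikar, A. Newman. Aggregating inconsistent information: ranking and clustering. *J. ACM*, 2008.
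* [AOSS18] S. Assadi, K. Onak, B. Schieber, S. Solomon. Fully dynamic maximal independent set with sublinear update time. STOC 2018.
* [BBD+26] G. Blelloch, A. Brady, L. Dhulipala, J. Fineman, J. Lo. Parallel batch-dynamic maximal independent set. arXiv:2604.07515, 2026.
* [BBF+26] A. Bernstein et al. Separations between oblivious and adaptive adversaries for natural dynamic graph problems. SODA 2026.
* [BDH+19] S. Behnezhad, M. Derakhshan, M. Hajiaghayi, C. Stein, M. Sudan. Fully dynamic maximal independent set with polylogarithmic update time. FOCS 2019.
* [BEJM21] M. Bateni, H. Esfandiari, R. Jayaram, V. Mirrokni. Optimal fully dynamic $k$-centers clustering. arXiv, December 2021.
* [BFH19] A. Bernstein, S. Forster, M. Henzinger. A deamortization approach for dynamic spanner and dynamic maximal matching. SODA 2019.
* [BGK+22] S. Bhattacharya, F. Grandoni, J. Kulkarni, Q. Liu, S. Solomon. Fully dynamic $(\Delta+1)$-coloring in $O(1)$ update time. *ACM Trans. Algorithms*, 2022.
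* [CHK16] K. Censor-Hillel, E. Haramaty, Z. Karnin. Optimal dynamic distributed MIS. PODC 2016.
* [CZ19] S. Chechik, T. Zhang. Fully dynamic maximal independent set in expected poly-log update time. FOCS 2019.
* [DK26] R. Das, W. Kuszmaul. History-independent maximal matchings can be surprisingly efficient, and lead to better worst-case guarantees. SODA 2026.
* [DMM26] M. Dalirrooyfard, K. Makarychev, S. Mitrović. A simple average-case analysis of recursive randomized greedy MIS. arXiv:2604.01462, 2026.
* [HP20] M. Henzinger, P. Peng. Constant-time dynamic $(\Delta+1)$-coloring. STACS 2020.
* [Sol16] S. Solomon. Fully dynamic maximal matching in constant update time. FOCS 2016.
* [YYI09] Y. Yoshida, M. Yamamoto, H. Ito. An improved constant-time approximation algorithm for maximum matchings. STOC 2009.
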